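\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\maxdeg}{maxdeg}
\DeclareMathOperator{\gin}{gin}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
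\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Sing}{Sing}

\title[The maximal regularity of surfaces]{The maximal regularity of projective surfaces of given degree and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Eisenbud-Goto conjecture predicts $\reg X\le d-e+1$ for a nondegenerate variety of degree $d$ and codimension $e$. J. I. Han and S. Kwak showed that it fails for singular surfaces in $\PP^4$.

In this paper, we prove that surfaces of codimension $e\ge2$ satisfy $\reg X\le d^2/(4e)+O_e(d)$. For every $e\ge 2$ and all large $d$, we construct surfaces with $\reg X\ge d^2/(4e+7)$, so the constant $4$ is optimal. The upper bound follows from a Halphen type inequality for the sum of the regularity and the sectional genus, which is asymptotically sharp in each codimension. We also prove that all members of the Han-Kwak family are counterexamples.
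\end{abstract}

\maketitle

\section{Introduction}

A projective variety $X\subseteq\PP^r$ is \textit{$m$-regular} if
\[
\rH^i(\PP^r,\cI_X(m-i))=0\quad\text{for all }i\ge1,
\]
and the least such $m$ is its \textit{regularity} $\reg X$. It is an upper bound for $\maxdeg X$, the largest degree of a minimal generator of the homogeneous ideal $I_X$.

For nondegenerate $X$ of degree $d$ and codimension $e$, Eisenbud and Goto conjectured that $\reg X\le d-e+1$ (\cite{EG}). This is true for curves (\cite{GLP}), smooth surfaces (\cite{L}), and normal surfaces with mild singularities (\cite{N}). J. McCullough and I. Peeva disproved the conjecture (\cite{MP}), and J. Choe gave counterexamples in every dimension at least three and every codimension at least two (\cite{C}).

Surface counterexamples were found by J. I. Han and S. Kwak (\cite{HK}). For $m\ge6$, they considered the image $X_m\subseteq\PP^4$ of the rational map
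\[
[y_0,y_1,y_2]\mapsto[y_1^{m-1}y_2,\ y_0^{m-1}y_1,\ y_1^m+y_1^{m-3}y_2^3,\ y_0^m,\ y_2^{m-1}y_0].
\]
Their main theorem says that $\deg X_m=m^2-m+3$, and that $\maxdeg X_m\ge\frac32m^2-\frac72m+1$ if $6\mid m$ and two explicit matrices are invertible. They verified the invertibility for $m\le162$. This lower bound is about $\frac32d$. In the other direction, S. Kwak, building on the thesis of Greenberg, obtained the upper bound $(d-e+1)d-(2e+1)$ for the regularity of singular surfaces (\cite[Theorem 3.3]{K}). Its leading term is $d^2$ in every codimension.

We determine the optimal leading term up to a factor which tends to $1$ as the codimension grows. The first result gives the examples.

\begin{mainthm}\label{thmA}
Let $e\ge2$. For every sufficiently large $d$, there is a nondegenerate surface $X\subseteq\PP^{e+2}$ of degree $d$ with
\[
\maxdeg X\ge\frac{d^2}{4e+7}.
\]
For $e=2$, there is one with $\maxdeg X\ge\frac{d^2}{12}-O(d)$.
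\end{mainthm}

The second result shows that any surface with regularity of this size lies on a threefold of small degree. The \textit{sectional genus} of $X$ is the arithmetic genus of a general hyperplane section.

\begin{mainthm}\label{thmB}
For every $\varepsilon>0$, there is a constant $c$ with the following property. Let $X$ be a nondegenerate surface of degree $d\ge c$, codimension $e$, and sectional genus $\pi$. If $\reg X\ge\varepsilon d^2$, then $X$ lies on a threefold of degree $s\ge 2e$ such that
\[
\reg X+\pi\le\frac{d^2}{2s}+cd.
\]
In particular, $\reg X+\pi\le\frac{d^2}{4e}+cd$.
\end{mainthm}

The term $d^2/(2s)$ is the leading term of Halphen's bound for the genus of a curve on a surface of degree $s$ (\cite{GP}). The coefficient $1/(4e)$ in the last inequality is optimal for every $e\ge2$ (Proposition \ref{sharp}).

\begin{maincor}\label{corC}
Let $R(d,e)$ be the maximal regularity of a nondegenerate surface of degree $d$ and codimension $e$. For fixed $e\ge2$ and large $d$,
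\[
\frac{d^2}{4e+7}\le R(d,e)\le\frac{d^2}{4e}+O_e(d).
\]
Moreover, $\frac{d^2}{12}-O(d)\le\max_eR(d,e)\le\frac{d^2}{8}+O(d)$.
\end{maincor}

We do not determine the exact leading coefficient of $R(d,e)$ for a fixed $e$; see Section \ref{questions}. Finally, we remove both hypotheses from the theorem of Han and Kwak.

\begin{mainthm}\label{thmD}
For every $m\ge6$, the surface $X_m$ is a counterexample to the Eisenbud-Goto conjecture, and
\[
\maxdeg X_m\ge\begin{cases}\frac32m^2-\frac72m+1&\text{if }3\mid m,\\[2pt] \frac32m^2-\frac72m+2&\text{otherwise.}\end{cases}
\]
\end{mainthm}

These are the values predicted for $\reg X_m$ in \cite{HK}. We prove only the lower bound.

The surfaces in Theorem \ref{thmA} are ruled over curves on a rational elliptic surface, and the degree of a generator is forced by the self-intersection number of a residual divisor. This mechanism is due to T. H. H\`a and T. N. Trung, who used it to show that the $n$-th symbolic power of the ideal of a fixed surface in $\PP^4$ can have regularity quadratic in $n$ (\cite[Theorem 1.4]{HT}). We use it for varying integral curves and for other families of lines. To prove Theorem \ref{thmB}, we use Green's crystallization principle to attach a very negative embedded curve to $X$. We then apply Castelnuovo's method to a hypersurface section through this curve. The inequality $s\ge2e$ comes from Clifford's theorem.

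\medskip
The ground field $\KK$ is algebraically closed of characteristic zero. Varieties, in particular curves, surfaces, and threefolds, are integral. The homogeneous coordinate ring of $X$ is $S_X$, and its Hilbert function is $\HF_X$.

\section{Preliminaries}

\noindent\textit{2.1.} \textbf{Generic initial ideals.}
Let $I\subseteq\KK[x_0,\dots,x_r]$ be a homogeneous ideal, and let $\gin I$ be its generic initial ideal for the reverse lexicographic order with $x_0>\dots>x_r$. We use the following facts from \cite{BS}, \cite{EK}, and \cite[Section 2]{G}.
\begin{itemize}
\item The ideal $\gin I$ is strongly stable, and the largest degree of its minimal generators is $\reg I$. If $I$ is saturated, no minimal generator involves $x_r$.
\item Setting $x_r=0$ in $\gin I$ gives the generic initial ideal of the restriction of $I$ to a general hyperplane.
\item For a monomial $x_{i_1}\cdots x_{i_n}$ with $i_1\le\dots\le i_n$, call the monomials $x_{i_1}\cdots x_{i_p}$ its \textit{initial segments}. Each monomial in $\gin I$ has exactly one initial segment which is a minimal generator.
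\end{itemize}
We need the crystallization principle in the following form.

\begin{prop}[{\cite[Proposition 2.28]{G}}]\label{cryst}
Suppose $\gin I$ has no minimal generator of degree $k+1$, and let $J$ be the ideal generated by $I_{\le k}$. Then $\gin J$ is generated by $(\gin I)_{\le k}$. In particular, $J$ is $k$-regular.
\end{prop}

\noindent\textit{2.2.} \textbf{Hilbert functions.}
A curve of degree $\gamma$ is $\gamma$-regular, and it is $(\gamma-r+2)$-regular if it is nondegenerate in $\PP^r$ (\cite{GLP}). A surface $X$ of degree $d$ is cut out set-theoretically by forms of degree $d$. Restriction to a general hyperplane gives
\begin{equation}\label{h0}
\HF_X(l)\le h^0(\cO_X(l))\le\sum_{i=0}^l(di+1)\le d(l+1)^2.
\end{equation}
For a finite scheme $Z$ of length $D$ in a projective space, we put
\[
\Delta(Z):=\sum_{i\ge0}\bigl(D-\HF_Z(i)\bigr).
\]

\begin{lem}\label{hilb}
Let $Z$ be a finite scheme of length $D$.
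\begin{enumerate}
\item If $Z$ is a general hyperplane section of a one-dimensional scheme $Y$, then $\chi(\cO_Y)\ge D-\Delta(Z)$.
\item If $(I_Z)_{\le\kappa}$ defines a finite scheme, then $\Delta(Z)\le D\bigl(\kappa+3\lceil\sqrt D\rceil\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\HF_Y(i)-\HF_Y(i-1)\ge\HF_Z(i)$. Summing up gives $Dl+\chi(\cO_Y)\ge D(l+1)-\Delta(Z)$ for $l\gg0$.

(2) Put $q=\lceil\sqrt D\rceil$. It is enough to show $\HF_Z(\kappa+3q)=D$, so suppose not. The differences $h_i=\HF_Z(i)-\HF_Z(i-1)$ form the Hilbert function of the Artinian reduction of $\gin I_Z$, and $h_i>0$ for $0\le i\le\kappa+3q$.

Let $\kappa\le i\le\kappa+3q$. Then $\gin I_Z$ has a minimal generator of degree $i+1$. Otherwise $Z$ would lie in an $i$-regular finite scheme by Proposition \ref{cryst}, and $\HF_Z(i)=D$. Hence Macaulay's bound gives $h_{i+1}<h_i$ whenever $h_i\le i$. As $\sum h_i=D$, some $i$ with $\kappa+q\le i\le\kappa+2q$ has $h_i\le q$. Then $h_{i+q}\le0$, a contradiction.
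\end{proof}

\noindent\textit{2.3.} \textbf{A rational elliptic surface.}
Let $\Sigma$ be the blow-up of $\PP^2$ at the nine base points of a general pencil of cubics. Denote the class of a line by $\ell$ and the exceptional curves by $E_1,\dots,E_9$. The class $F=-K_\Sigma=3\ell-\sum E_i$ defines an elliptic fibration $\Sigma\to\PP^1$ with integral fibers. By adjunction, the curves of negative self-intersection are exactly the sections, and they have self-intersection $-1$. An effective divisor $G$ with $G\cdot F=1$ is the sum of a section and some fibers. Therefore
\begin{equation}\label{square}
G\text{ effective and }G\cdot F=1\quad\Longrightarrow\quad G^2\ge-1.
\end{equation}

Let $h$ be a nef and big divisor on $\Sigma$. The Kawamata-Viehweg theorem gives $\rH^1(h-F)=\rH^1(h)=0$. So $\rH^0(\Sigma,h)$ has dimension $1+(h^2+h\cdot F)/2$, and it restricts onto the space of sections of $h$ on every fiber. In particular, if $h\cdot F=3$, then $|h|$ is base point free and embeds each fiber as a plane cubic.

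\section{Counterexamples to the Eisenbud-Goto conjecture}

Let $z_0,z_1,x_0,\dots,x_e$ be the coordinates of $\PP^{e+2}$ and let $L$ be the line $V(x_0,\dots,x_e)$. Fix a basis $\sigma_0,\sigma_1$ of $\rH^0(\Sigma,F)$. We use two types of families of lines meeting $L$. In both types, $h$ is a base point free divisor on $\Sigma$ with
\[
\delta:=h\cdot F\in\{2,3\},\qquad h^2=2e-\delta,
\]
and $\xi=(\xi_0,\dots,\xi_e)$ is a basis of $\rH^0(\Sigma,h)$.

\begin{defn}
\textit{Type I.} Let $e\ge3$, and let $h$ be nef with $h\cdot F=3$ and $h^2=2e-3$. For $p\in\Sigma$, let $\Lambda_p$ be the line joining $[\sigma_0(p),\sigma_1(p),0]$ and $[0,0,\xi(p)]$.

\textit{Type II.} Let $e=2$ and $h=F+E_1+E_9$. This is the pullback of the anticanonical class of the del Pezzo surface of degree two obtained by contracting $E_1$ and $E_9$. Let $\epsilon_i$ be the section defining $E_i$, and take $\xi_1=\sigma_1\epsilon_1\epsilon_9$ and $\xi_2=-\sigma_0\epsilon_1\epsilon_9$. The ring $R=\bigoplus_n\rH^0(nh)$ is a hypersurface ring generated by $\xi_0,\xi_1,\xi_2$ and an element $w$ of degree two. After adding a multiple of $\xi_0^2$ to $w$, we may write $w=\epsilon_1w'$. For $p\notin E_9$, let
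\[
\Lambda_p=\bigl\{[z_0,z_1,\lambda\xi(p)]\ \big|\ \epsilon_9(p)\bigl(z_0\sigma_1(p)-z_1\sigma_0(p)\bigr)=\lambda w'(p)\bigr\}.
\]
If also $p\notin E_1$, the condition reads $z_0\xi_1(p)+z_1\xi_2(p)=\lambda w(p)$.

In either type, a smooth curve $C\subseteq\Sigma$ is \textit{admissible} if $F\cdot C=\delta j-1$ for an integer $j\ge2$ and, in Type II, $C\cap E_9=\emptyset$. For such a curve, we put $X_C=\bigcup_{p\in C}\Lambda_p$.
\end{defn}

Fix an admissible curve $C$. We trivialize $\cO(F)$ by $\sigma_0$, and $\cO(h)$ by a section which is not identically zero on $C$. Then all the sections above become elements of the local ring $\cO_{\Sigma,C}$. Put $\alpha=0$ in Type I and $\alpha=w/\xi_1$ in Type II. The lines are parametrized by
\[
\Phi:\KK[z,x]\to\cO_{\Sigma,C}[\lambda],\qquad z_0\mapsto\sigma_0+\lambda\alpha,\quad z_1\mapsto\sigma_1,\quad x_i\mapsto\lambda\xi_i .
\]
A form $P$ lies in $I_{X_C}$ if and only if all coefficients of $\Phi(P)$ vanish on $C$. We write $\ord P$ for the order of $\Phi(P)$ in $\lambda$, with $\ord P=\infty$ if $\Phi(P)=0$. The coefficient of $\lambda^{\ord P}$ is the \textit{leading coefficient} of $P$. Let $K=\KK(\PP^1)$, let $\Sigma_K$ be the generic fiber, and put $V_n=\rH^0(\Sigma_K,nh)$. Then $\dim_KV_n=\delta n$ for $n\ge1$.

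\begin{lem}\label{leading}
The leading coefficient of a form of degree $k$ and order $n$ is a global section of $(k-n)F+nh$. The leading coefficients of the forms of order $n$ span $V_n$ over $K$.
\end{lem}

\begin{proof}
In Type I, we have $\Phi(P)=\sum\lambda^nP_n(\sigma,\xi)$, where $P_n$ is the part of $P$ of degree $n$ in $x$. This gives the first statement. The second holds since a plane cubic is projectively normal.

In Type II, $\Phi$ factors through $R[z_0,z_1]$, where $f\in R_n$ is sent to $\lambda^nf$. The elements $\theta=z_0\xi_1+z_1\xi_2$ and $w$ have the same image $\lambda^2w$. So $\lambda^nf$ is the image of a form for every $f\in R_n$, and the second statement follows since $R_n$ spans $V_n$.

As $\xi_1,\xi_2$ is a regular sequence in the domain $R$, the element $\theta$ generates a prime ideal. By dimension, this ideal is the kernel of
\[
R[z_0,z_1]\to\bigoplus_{i,n}\rH^0(iF+nh),\qquad z_0\mapsto\sigma_0,\quad z_1\mapsto\sigma_1.
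\]
Write the image of $P$ in $R[z_0,z_1]$ as $\sum P_n$, where $P_n$ has coefficients in $R_n$ and degree $k-n$ in $z$. If the first nonzero $P_n$ equals $\theta P'$, replace it by $wP'$, which has coefficients in $R_{n+1}$ and degree $k-n-1$ in $z$. This does not change $\Phi(P)$. After finitely many steps, the first nonzero $P_n$ is not divisible by $\theta$. Its image in $\rH^0((k-n)F+nh)$ is then the leading coefficient.
\end{proof}

\begin{lem}\label{ruled}
Let $C$ be admissible with $F\cdot C=\delta j-1$. Then $X=X_C$ is a nondegenerate surface of degree $(F+h)\cdot C$, and
\[
\maxdeg X\ge j-\frac{1+(jh-C)^2}{2}.
\]
Its sectional genus is at least $g(C)+\delta j^2/2-1$.
\end{lem}

\begin{proof}
Put $a=F\cdot C$ and $b=h\cdot C$. As $C^2=2g(C)-2+a>0$, we have $b>0$. The lines $\Lambda_p$ form a ruled surface $\wt X\to C$. The preimage of $L$ is the section $C_0=\{\lambda=0\}$, which has degree $a$. A hyperplane through $L$ pulls back to the sum of $C_0$ and $b$ fibers. Hence the hyperplane class is ample on $\wt X$, with self-intersection $a+b$.

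A general point of a general $\Lambda_p$ determines $p$. Indeed, it determines the fiber through $p$ and the point $[\xi(p)]$ in Type I, and the point $[\xi(p),w(p)]$ of the del Pezzo surface in Type II. So $\wt X$ is the normalization of $X$, and $\deg X=a+b$.

Suppose $P\in I_X$ has finite order $n$. Its leading coefficient is a nonzero element of $V_n$ vanishing on $C$. Thus $\delta n\ge a$, that is, $n\ge j$. Nonzero linear forms have order at most one, so $X$ is nondegenerate.

We claim that $I_X$ contains a form of order exactly $j$. Let $(\cO,\mathfrak m)$ be the local ring of $\PP^{e+2}$ at the generic point of $L$. The map $\Phi$ extends to $\cO\to\cO_{\Sigma,C}[[\lambda]]$. By Lemma \ref{leading}, the coefficients of $\lambda^n$ of the elements of order at least $n$ form exactly the space $V_n$. On the genus one curve $\Sigma_K$, the divisor $nh-C$ has positive degree for $n\ge j$. Hence the restriction $V_n\to\KK(C)$ is surjective with nonzero kernel for all $n\ge j$.

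Choose $f\in\cO$ of order $j$ whose leading coefficient vanishes on $C$. By successively subtracting elements of order greater than $j$, we can make $f|_{\wt X}$ vanish to any prescribed order along $C_0$. The discrete valuation ring $\cO_{\wt X,C_0}$ is the normalization of $\cO_{X,L}$, so its elements of sufficiently high order lie in $\mathfrak m^{j+1}\cO_{X,L}$. After subtracting an element of $\mathfrak m^{j+1}$, we thus get $f|_X=0$, while $f$ still has order $j$. Clearing denominators proves the claim.

It follows that any minimal generating set of $I_X$ contains a form of order $j$. Let $k$ be its degree. By Lemma \ref{leading}, the class $G=(k-j)F+jh-C$ is effective, and $G\cdot F=1$. Now (\ref{square}) gives $2(k-j)+(jh-C)^2\ge-1$, which is the required bound.

Finally, $\wt X$ has sectional genus $g(C)$. Comparing Hilbert polynomials, the sectional genus of $X$ exceeds this by at least the length of $\cO_{\wt X,C_0}/\cO_{X,L}$. The $\cO$-module $\cO_{\wt X,C_0}/(\lambda^j)$ has length $aj$, and the image of $\cO$ in it has length at most $\sum_{n<j}\dim V_n=1+\delta j(j-1)/2$. The difference is at least $\delta j^2/2-1$.
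\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We first choose $h$ and the class $Q$ of a conic bundle on $\Sigma$, so that $Q^2=0$ and $Q\cdot F=2$. We write $b=h\cdot Q$.

For $e=2$, use Type II and $Q=3\ell-2E_1-E_2-\dots-E_6$. Then $b=4$ and $Q\cdot E_9=0$.

For $e\ge3$, put $v=4e+6$ and let $u$ be the multiple of $6$ nearest to $v$. Then $|u-v|\le2$, and $b:=u/3-2$ is even. The integer $3b-2e+3$ is odd and positive. By Lagrange's theorem, it equals $\sum_{i=2}^9t_i^2$ for some integers with $t_2=1$ and $t_3=0$. Put $m_i=b/2+t_i$ and $m_0=(3-b+\sum_{i=2}^9m_i)/2\in\ZZ$, and define
\[
h=m_0\ell-(m_0-b)E_1-\sum_{i=2}^9m_iE_i,\qquad Q=\ell-E_1.
\]
Then $h\cdot Q=b$, $h\cdot F=3$, and $h^2=3b-\sum t_i^2=2e-3$. By Riemann-Roch, $h$ is effective. If it is not nef, there is a section $G$ with $h\cdot G<0$. As $(h-3G)\cdot F=0$, the Hodge index theorem gives
\[
0\ge(h-3G)^2=2e-12-6\,h\cdot G\ge2e-6\ge0.
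\]
So $h-3G$ is an integer multiple of $F$. This contradicts $h\cdot(E_2-E_3)=1$. Hence $h$ is nef, and we can use Type I.

Let $\Sigma'$ be $\Sigma$ in Type I and the contraction of $E_9$ in Type II. The map $\Pic\Sigma'\to\ZZ^2$, $A\mapsto(A\cdot F,A\cdot h)$ is surjective: consider $E_2,E_3$ in Type I and $E_1,E_2$ in Type II. So we can fix finitely many very ample classes $A$ on $\Sigma'$ with $A\cdot F\equiv-1\pmod\delta$, such that $A\cdot(F+h)$ takes all values modulo $\delta(b+2)$.

For a positive multiple $n$ of $\delta$, a general $C\in|nQ+A|$ is admissible. The degrees $d=\deg X_C=n(b+2)+A\cdot(F+h)$ cover all large integers. As $j=2n/\delta+O(1)$, Lemma \ref{ruled} gives
\[
\maxdeg X_C\ge-\frac{n^2}2\Bigl(\frac2\delta h-Q\Bigr)^2-O(n)=\frac{2(\delta b-h^2)}{\delta^2(b+2)^2}\,d^2-O(d).
\]
For $e=2$, the coefficient of $d^2$ is $\frac1{12}>\frac1{15}$. For $e\ge3$, it is
\[
\frac{2u-v}{u^2}=\frac1v\Bigl(1-\frac{(u-v)^2}{u^2}\Bigr)>\frac1{v+1}=\frac1{4e+7},
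\]
because $u^2\ge(v-2)^2>4(v+1)$.
\end{proof}

Other curves on the same surfaces show that Theorem \ref{thmB} is sharp.

\begin{prop}\label{sharp}
For every $e\ge2$, there are $\varepsilon>0$ and nondegenerate surfaces $X\subseteq\PP^{e+2}$ of arbitrarily large degree $d$ with $\reg X\ge\varepsilon d^2$ and $\reg X+\pi\ge\frac{d^2}{4e}-O(d)$.
\end{prop}

\begin{proof}
Take $h$ and one of the classes $A$ from the previous proof. By the Hodge index theorem, the curves orthogonal to $h$ are disjoint sections $G_1,\dots,G_p$. The same theorem applied to $h$ and $F+\sum G_i$ gives $p\,h^2\le\delta^2$, so $p\le3$. Since $\Pic\Sigma$ has rank ten, there is a nonzero class $D$ orthogonal to $F$, $h$, and all $G_i$. We have $D^2<0$.

The class $h$ is ample on the contraction of the $G_i$, so $Mh+D$ is base point free for some $M>0$. A general $C\in|n(Mh+D)+A|$ is admissible, with $j=nM+O(1)$ and $d=2enM+O(1)$. By Lemma \ref{ruled} and adjunction,
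\[
\reg X_C\ge-\frac{n^2}2D^2-O(n),\qquad \pi\ge\frac{n^2}2\bigl(M^2h^2+D^2+\delta M^2\bigr)-O(n).
\]
The sum of the right hand sides is $en^2M^2-O(n)=d^2/(4e)-O(d)$.
\end{proof}

\begin{exmp}
In Type II, let $Q$ be as in the proof of Theorem \ref{thmA}, and let $G=2\ell-E_1-E_2-E_3-E_4-E_7$. This is a $(-1)$-curve with $Q\cdot G=1$. Contracting the components of the fibers of $Q$ which miss $G$ gives the Hirzebruch surface $\mathbb F_1$. So for $n\ge1$, a general $C\in|nQ+G|$ is a smooth rational curve disjoint from $E_9$. We have $j=n+1$, $h\cdot C=4n+2$, and $C^2=2n-1$. Hence $X_C\subseteq\PP^4$ is a rational surface with
\[
\deg X_C=6n+3,\qquad\maxdeg X_C\ge3n^2+4n+2.
\]
For $n=1$, this is a counterexample of degree $9$. The smallest one in \cite{HK} has degree $11$.
\end{exmp}

Next we treat the surfaces $X_m$. Instead of the large matrices of \cite{HK}, we use a $3\times4$ matrix of polynomials. As in \cite[Section 2]{HT}, the point is to control the common factor of its maximal minors.

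\begin{proof}[Proof of Theorem \ref{thmD}]
Give $x_0,\dots,x_4$ the weights $0,m-1,0,m,1$, which record the degree in $y_0$. The ideal $I=I_{X_m}$ is homogeneous for the weight. The monomials in $x_1,x_3,x_4$ of weight $2m-2$ are
\[
M_1=x_1^2,\quad M_2=x_1x_4^{m-1},\quad M_3=x_4^{2m-2},\quad M_4=x_3x_4^{m-2}.
\]
Substitute $y_0=y_1=1$ and $y_2=y$, and put $\tau=x_2/x_0=(1+y^3)/y$. The fractions $M_i/x_0^{\deg M_i}$ become $y^{-2}$ times
\begin{equation}\label{four}
1,\quad y^c,\quad y^{2c},\quad y^p,\qquad\text{where } c=m^2-3m+3,\quad p=c-(m-2).
\end{equation}
Note that $c$ is odd and $\gcd(c,p)=1$. A form $\sum a_i(x_0,x_2)M_i$ lies in $I$ if and only if the $a_i(1,\tau)$ give a linear relation among the elements (\ref{four}) of
\[
B=\KK[\tau][y]/(y^3-\tau y+1).
\]
This is a free $\KK[\tau]$-module with basis $1,y,y^2$. Let $P_i\in\KK[\tau]$ be the signed determinant of the three elements left after omitting the $i$-th element of (\ref{four}).

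Let $\eta_1,\eta_2,\eta_3$ be the roots of $y^3-\tau y+1$. The determinant of $y^{n_1},y^{n_2},y^{n_3}$ is $\det(\eta_a^{n_b})$ divided by the Vandermonde determinant. At $\tau=\infty$, the roots have leading terms $\tau^{-1}$, $\tau^{1/2}$, $-\tau^{1/2}$. For the exponents $n,c,2c$ with $0\le n<c$, the dominant term of $\det(\eta_a^{n_b})$ is $\eta_1^n(\eta_2^c\eta_3^{2c}-\eta_2^{2c}\eta_3^c)$. It has degree $3c/2-n$ since $c$ is odd. Therefore
\[
P_1\ne0,\qquad\deg P_4=(3c-3)/2.
\]

The ideal $I$ has no nonzero element of weight less than $2m-2$. Indeed, multiplying it by a power of $x_4$ would give a relation among $y^c,y^{2c},y^p$, contrary to $P_1\ne0$. Hence $I$ has a minimal generator of weight $2m-2$. The corresponding relation is a multiple of $(P_1,\dots,P_4)/g$, where $g=\gcd(P_1,\dots,P_4)$. So the generator has degree at least
\[
\deg P_4-\deg g+\deg M_4=\tfrac32m^2-\tfrac72m+2-\deg g.
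\]

It remains to bound $\deg g$. Suppose $g(\tau_0)=0$, so that the elements (\ref{four}) do not span $B_0=B/(\tau-\tau_0)$. The first three span the subalgebra $B'$ generated by $y^c$. The derivative of $y^c$ is nonzero at each root of $y^3-\tau_0y+1$. As $B'\ne B_0$, there must be two distinct roots $\eta,\eta'$ with $\eta^c=\eta'^c$.

If $\dim B'=2$, then $B'=\{f\mid f(\eta)=f(\eta')\}$. This does not contain $y^p$ since $\gcd(c,p)=1$, a contradiction. So $B'=\KK$. Then the three roots are distinct, their ratios are $c$-th roots of unity, and their sum is zero. This forces the ratios to be primitive cube roots of unity. Thus $\tau_0=0$ and $3\mid c$, that is, $3\mid m$.

In that case $p\equiv2\pmod3$, and $y^3=\tau y-1$ gives
\[
y^c\equiv\pm\bigl(1-\tfrac c3\tau y\bigr)\pmod{\tau^2},\qquad y^p\equiv\pm y^2\pmod\tau.
\]
So $P_3$ has a simple zero at $\tau=0$. We conclude that $\deg g\le1$ if $3\mid m$, and $\deg g=0$ otherwise. For $m\ge6$, the resulting bound exceeds $\deg X_m-1=m^2-m+2$.
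\end{proof}

\section{Surfaces of large regularity}

We first show that certain threefolds cannot contain the surfaces of Theorem \ref{thmB}. Consider the following condition on a nondegenerate threefold $W\subseteq\PP^{e+2}$:
\begin{equation}\tag{$*$}
\deg W<2e,\text{ or $W$ is a cone over a curve with a line as vertex.}
\end{equation}
Let $V$ be the normalization of $W$, and let $H$ denote the pullbacks of the hyperplane class. We call a Weil divisor on $V$ \textit{almost Cartier} if it is Cartier outside a finite set.

\begin{lem}\label{cartier}
If $W$ satisfies $(*)$, then there is a projective resolution $\mu:\wt V\to V$ with the following properties.
\begin{enumerate}
\item $\rH^2(\cO_{\wt V})=0$.
\item Every divisor on $\wt V$ has a positive multiple which is algebraically equivalent to a divisor $G$ with $\mu_*G$ almost Cartier.
\end{enumerate}
\end{lem}

\begin{proof}
If $W$ is a cone as in $(*)$, take the natural $\PP^2$-bundle over the normalization of the base curve. Then (1) is clear. Also (2) holds, since $\NS(\wt V)_{\mathbb Q}$ is spanned by $H$ and the exceptional divisor.

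Suppose $\deg W<2e$, and let $\mu$ be a resolution which is an isomorphism over the smooth locus. Take a general pencil of hyperplanes. Its base locus on $V$ is a smooth curve $B$ disjoint from $\Sing V$, and $h^0(B,H)\ge e+1$. By Clifford's theorem, $H|_B$ is nonspecial. So $\rH^1(B,iH)=0$ for all $i\ge1$.

Let $S$ be the generic member of the pencil on $V$. It is a normal surface over $K=\KK(t)$, whose singular points are the generic points of the curves in $\Sing V$. Let $\wt S\to S$ be the induced resolution. The maps $\rH^2(\cO_S(i-1))\to\rH^2(\cO_S(i))$ are injective for $i\ge1$, so $\rH^2(\cO_S)=0$. By the Leray spectral sequence, $\rH^2(\cO_{\wt S})=0$ and $\rH^1(\cO_{\wt S})\to\rH^0(R^1\mu_*\cO_{\wt S})$ is surjective. The Kawamata-Viehweg theorem gives $\rH^i(\wt V,-H)=0$ for $i\le2$. Hence (1) holds, and $\rH^1(\cO_{\wt V})\otimes K\cong\rH^1(\cO_{\wt S})$.

For (2), we may assume $S$ is singular. Choose an effective exceptional divisor $Z$ on $\wt S$ such that $-Z$ is $\mu$-ample and $R^1\mu_*\cO(-iZ)=0$ for all $i\ge1$. Then $\rH^1(\cO_Z(-iZ))=0$ for all $i\ge1$. So a trivialization of a line bundle on $Z$ extends to every $iZ$. By the theorem on formal functions, such a line bundle descends to $S$ (cf. \cite{A}).

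Let $A=\Pic^0(\wt V)$. The group $\Pic^0_{Z/K}$ has tangent space $\rH^1(\cO_Z)$, and it consists of the classes of degree zero on all components of $Z$ (\cite[Sections 8.4 and 9.2]{BLR}). As $\rH^1(\cO_Z)$ is a quotient of $\rH^0(R^1\mu_*\cO_{\wt S})$, the homomorphism $A_K\to\Pic^0_{Z/K}$ is surjective on tangent spaces, hence surjective. Its kernel is the closure of a set of torsion points, so it comes from a subgroup $A'$ of $A$. An abelian variety contains no rational curve, and thus
\[
\Pic^0_{Z/K}(K)=(A/A')(K)=(A/A')(\KK).
\]
Therefore every line bundle on $Z$ of degree zero on all components is the restriction of an element of $A(\KK)$.

Now let $D$ be a divisor on $\wt V$. The intersection matrix of the components of $Z$ is negative definite. So there are $n>0$ and a $\mu$-exceptional divisor $E$ such that $nD+E$ has degree zero on all of them. By the above, $nD$ is algebraically equivalent to a divisor $G$ such that $G+E$ is trivial on $Z$. Then $\mu_*G=\mu_*(G+E)$ is Cartier at the generic points of all curves in $\Sing V$.
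\end{proof}

\begin{prop}\label{linear}
For all $s$ and $e$, there is an integer $c$ with the following property. If $W\subseteq\PP^{e+2}$ has degree $s$ and satisfies $(*)$, and $X\subseteq W$ is a surface of degree $d$, then $\cI_X(cd)$ is globally generated outside a finite set.
\end{prop}

\begin{proof}
In the first two steps, $W$ is fixed and the constants may depend on $W$.

\textit{Step 1: the normalization.} By Lemma \ref{cartier}, there are finitely many divisors $G_i$ on $\wt V$ which generate a subgroup of finite index in $\NS(\wt V)$, and whose images $\mu_*G_i$ are almost Cartier. Let $X_1\subseteq V$ be a prime divisor over $X$, and let $\wt X_1$ be its strict transform. Both $\wt X_1$ and $dH-\wt X_1$ are effective classes. Hence
\[
0\le\wt X_1\cdot A_1\cdot A_2\le d\,H\cdot A_1\cdot A_2
\]
for all ample $A_1,A_2$. By the Hodge index theorem, finitely many such intersection numbers determine a numerical class. So we can write
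\[
-\wt X_1\sim\sum n_iG_i+D,\qquad|n_i|=O(d),
\]
where $D$ lies in one of finitely many algebraic equivalence classes.

The sheaves $\cO_V(\mu_*D)$ and $\cO_V(\pm\mu_*G_i)$ form a bounded family, so one fixed twist makes all of them globally generated. Outside a finite set, $\cO_V(-X_1)$ is a tensor product of $O(d)$ of these sheaves. Thus, in the ring $R=\bigoplus_n\rH^0(V,nH)$, the ideal of $X_1$ contains an ideal $\mathfrak a$ which is generated in degrees $O(d)$ and defines $X_1$ outside a finite set.

\textit{Step 2: descent to $W$.} The ideal $\mathfrak a\cap S_W$ defines $X$ in $W$ outside a finite set. Fix a nonzero form $g\in S_W$ of positive degree with $gR\subseteq S_W$. Fix three linear forms generating a Noether normalization $P$ of $S_W/(g)$, and a finite free presentation $F_2\to F_0\to R/S_W\to0$ over $P$. Choose a surjection $F_1\to\mathfrak a/g\mathfrak a$ from a free $P$-module generated in degrees $O(d)$, and lift $F_1\to R/S_W$ to $F_0$. Then
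\[
(\mathfrak a\cap S_W)/g\mathfrak a=\ker(\mathfrak a/g\mathfrak a\to R/S_W)
\]
is a quotient of $M=\ker(F_1\oplus F_2\to F_0)$.

The matrix of this map has entries of degree $O(d)$, and its rank $\rho$ is at most the rank of $F_0$. Keep $\rho$ independent rows, which does not change $M$. Each choice of $\rho+1$ columns gives an element of $M$ by Cramer's rule. Divide these elements by the greatest common divisor of all $\rho\times\rho$ minors. The resulting elements have degree $O(d)$. They generate $M$ at each prime of height one, since one of the divided minors is a unit there.

The $S_W$-module $g\mathfrak a$ and the ideal $I_W$ are also generated in degrees $O(d)$. So forms of degree $O(d)$ generate $\cI_X$ outside a finite set.

\textit{Step 3: uniformity.} The threefolds in the statement are parametrized by a scheme of finite type. By Noetherian induction, it suffices to find one constant for a dense open subset of an irreducible family. Make the choices of Steps 1 and 2 on the geometric generic fiber. After a generically finite base change and shrinking of the base, the following finitely many data extend over the family, with the same properties on each fiber:
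\begin{itemize}
\item $V$, $\wt V$, the abelian variety $\Pic^0(\wt V)$, and the vanishing of $\rH^2(\cO_{\wt V})$;
\item the $G_i$, the ample divisors used in Step 1, and representatives of the cosets of $\sum\ZZ G_i$ in $\NS(\wt V)$;
\item $g$, $P$, generators of $I_W$ and $R$, and the presentation of $R/S_W$.
\end{itemize}
Since $\rH^2(\cO_{\wt V})=0$, line bundles on a closed fiber deform without obstruction. So the specialization map of N\'eron-Severi groups is surjective, and the chosen representatives serve for every fiber. Intersection numbers are constant in the family, and the sheaves in Step 1 form a bounded family over the whole base. Hence the same constants work for all fibers.
\end{proof}

From now on, we fix $\varepsilon>0$. All implied constants depend only on $\varepsilon$, and $d$ is large in terms of $\varepsilon$.

\begin{lem}\label{embedded}
Let $X\subseteq\PP^r$ be a surface of degree $d$ with $m:=\reg X\ge\varepsilon d^2$. Then there are integers $k,N\ge m-O(d)$, a curve $\Gamma$ of degree $\gamma=O(d)$, and a closed subscheme $X'\supseteq X$ of $\PP^r$ with the following properties.
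\begin{enumerate}
\item Every form of degree at most $k$ in $I_X$ vanishes on $X'$.
\item $\cL=\cI_X/\cI_{X'}$ is a torsion-free $\cO_\Gamma$-module of rank one, and $\chi(\cL)\le-\gamma N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C$ be a general hyperplane section of $X$. It is $d$-regular, so $\gin I_C$ is generated in degrees at most $d$. Let $\cQ_i$ be the set of monomials of degree $i$ in $x_0,\dots,x_{r-1}$ which lie in $\gin I_C$ but not in $\gin I_X$. Its cardinality is the dimension of the cokernel of $(I_X)_i\to(I_C)_i$. For $i>d$, this is $h^1(\cI_X(i-1))-h^1(\cI_X(i))$. By (\ref{h0}),
\[
\sum_{i>d}|\cQ_i|=h^1(\cI_X(d))\le d(d+1)^2.
\]
So we can fix $i$ with $m/4\le i\le m/2$ such that $q:=|\cQ_i|=O(d)$.

Every $u\in\cQ_i$ is divisible by $x_{r-1}$. Otherwise, replace the last $p$ variables of $u$ by $x_{r-1}$, for $p=0,\dots,i-d$. These monomials are distinct. They lie in $\gin I_C$, as the initial segment of $u$ of degree $d$ does. They do not lie in $\gin I_X$ by strong stability. This gives $q>i-d$, which is false for large $d$.

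If $u$ is a minimal generator of $\gin I_X$ of degree greater than $i$, then its initial segment of degree $i$ lies in $\cQ_i$. So $u$ is the product of this segment and a positive power of $x_{r-1}$. In particular, there are at most $q$ such generators, and one of them has degree $m$. Hence there is $k$ with $m-q\le k+1<m$ such that $\gin I_X$ has no minimal generator of degree $k+1$.

Let $J$ be the ideal generated by $(I_X)_{\le k}$, and let $\cG$ be the sheaf associated with $I_X/J$. Let $u_1,\dots,u_\rho$ be the minimal generators of $\gin I_X$ of degree greater than $k$, so that $1\le\rho\le q$. By Proposition \ref{cryst}, the monomials in $\gin I_X\setminus\gin J$ are exactly the $u_\nu x_{r-1}^ax_r^b$, and these are distinct. Therefore
\[
\chi(\cG(l))=\sum_{\nu=1}^\rho(l-\deg u_\nu+1).
\]
So $\cG$ has dimension one and multiplicity $\rho$. Since $\deg u_\nu\ge k+2$, we get $\rH^1(\cG(k))\ne0$.

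List the curves in the support of $\cG$ as $\Gamma_1,\dots,\Gamma_p$, repeating each according to the generic length of $\cG$ along it. Then $\sum\deg\Gamma_\nu=\rho$. Put $\cG_0=\cG$ and $\cG_\nu=\cI_{\Gamma_\nu}\cG_{\nu-1}$. The sheaf $\cG_p$ has finite support, so $\rH^1((\cG_{\nu-1}/\cG_\nu)(k))\ne0$ for some $\nu$. Put $\Gamma=\Gamma_\nu$ and $\gamma=\deg\Gamma\le\rho$.

The ideal of a curve is generated in degrees at most the degree of the curve. Hence $\cG_{\nu-1}/\cG_\nu$ is a quotient of a direct sum of copies of $\cG\otimes\cO_\Gamma(-\rho)$. As $\rH^1$ is right exact on $\Gamma$, we get $\rH^1(\cG\otimes\cO_\Gamma(k-\rho))\ne0$. By duality, there is a nonzero map $\cG\to\omega_\Gamma(\rho-k)$. Let $\cL$ be its image, and define $\cI_{X'}$ as the kernel of $\cI_X\to\cL$. Then (1) holds, and
\[
\chi(\cL)\le p_a(\Gamma)-1-\gamma(k-\rho)\le-\gamma(k-2\rho)
\]
since $p_a(\Gamma)\le\gamma^2\le\gamma\rho$. So we can take $N=k-2\rho$.
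\end{proof}

Now we prove the upper bounds.

\begin{proof}[Proof of Theorem \ref{thmB}]
A hypersurface has regularity $d$, so $r=e+2\ge4$ for large $d$. We use the notation of Lemma \ref{embedded}.

Let $f$ be a form of degree $n$ which vanishes on $\Gamma$ but not on $X$, and put $Y=X'\cap V(f)$. As $f$ annihilates $\cL$ and is a nonzerodivisor on $\cO_X$, the sequence
\[
0\to\cL\to\cO_Y\to\cO_{X\cap V(f)}\to0
\]
is exact. Here $\chi(\cO_{X\cap V(f)})=n(1-\pi)-d\binom n2$. A general hyperplane section $Z$ of $Y$ has length $D=nd+\gamma\ge n$. So Lemma \ref{hilb}(1) gives
\begin{equation}\label{key}
\gamma N+n\pi\le\Delta(Z).
\end{equation}
We apply this inequality three times. Note that $\pi\ge0$ and $N\ge\varepsilon d^2-O(d)$.

\textit{Step 1: $\gamma$ is bounded.} Take $n=\lceil\sqrt{6\gamma}\,\rceil$, which is less than $d$. A general projection of $X$ to $\PP^3$ has degree $d$, so
\[
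\HF_X(n)\ge\binom{n+3}3>n\gamma+1\ge\HF_\Gamma(n).
\]
Hence a form $f$ of degree $n$ as above exists. Together with $(I_X)_d$, it cuts out a finite scheme in the general hyperplane, and this scheme contains $Z$. As $D=O(d\sqrt\gamma)=O(d^{3/2})$, Lemma \ref{hilb}(2) with $\kappa=d$ and (\ref{key}) give $\gamma N=O(d^2\sqrt\gamma)$. Thus $\gamma=O(1)$.

In the rest of the proof, $f$ is a general element of $(I_\Gamma)_\gamma$. This linear system has base locus $\Gamma$, and now $D=\gamma(d+1)$.

\textit{Step 2: $X$ lies on a threefold of bounded degree.} Put $\kappa=\lfloor\varepsilon d/2\rfloor$. Suppose the zero set of $(I_X)_\kappa$ has dimension two. Then $(I_Z)_{\le\kappa}$ defines a finite scheme. Lemma \ref{hilb}(2) and (\ref{key}) give $N\le\varepsilon d^2/2+O(d^{3/2})$, which is false. So this zero set has a component $W$ of dimension at least three.

Let $X_0$ and $W_0$ be the closures of the images of $X$ and $W$ under a general projection to $\PP^4$. Every form of degree $\kappa$ vanishing on $X_0$ vanishes on $W_0$. Nonzero such forms exist by (\ref{h0}), since $\binom{\kappa+4}4>d(\kappa+1)^2$. Hence $W$ is a threefold, and $W_0$ is a hypersurface of degree $s=\deg W\le\kappa$. Moreover,
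\[
\min\Bigl(s,\frac\kappa2\Bigr)\frac{\kappa^3}{48}\le\sum_{i=0}^{s-1}\binom{\kappa-i+3}3=\HF_{W_0}(\kappa)\le\HF_{X_0}(\kappa)\le d(\kappa+1)^2.
\]
So $s=O(1)$.

A nonzero form of least degree in $I_{X_0}$ is irreducible and vanishes on $W_0$. It is therefore the equation of $W_0$, and $X_0\subseteq W_0$. A general projection maps a given point outside $W$ to a point outside $W_0$, so $X\subseteq W$. In particular, $W$ is nondegenerate and $r\le s+2$. Thus $W$ belongs to a bounded family, $I_W$ is generated in bounded degrees, and $X'\subseteq W$.

The forms of degree $k\ge\varepsilon d^2-O(d)$ do not generate $\cI_X$ at the generic point of $\Gamma$. By Proposition \ref{linear}, $W$ does not satisfy $(*)$. That is, $s\ge2e$ and $W$ is not a cone over a curve with a line as vertex.

\textit{Step 3: the inequality.} The system $(I_\Gamma)_\gamma$ maps $W$ onto a variety of dimension at least two. For $\gamma=1$, this holds since $W$ is not a cone with vertex $\Gamma$. For $\gamma\ge2$, there is a form of degree less than $\gamma$ vanishing on $\Gamma$ but not on $W$. Indeed, a linear form works if $\Gamma$ is degenerate, and otherwise $I_\Gamma$ is generated in degrees less than $\gamma$. The multiples of this form already map $W$ birationally.

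By Bertini's theorem, $W\cap V(f)$ is irreducible and generically reduced, and so is its general hyperplane section $T\supseteq Z$. The curve $T_{\mathrm{red}}$ has degree $t=\gamma s$. The scheme $T$ is defined by equations of bounded degree in a bounded number of variables, so the nilradical of $\cO_T$ has bounded length. Hence $Z\cap T_{\mathrm{red}}$ has length $D'\ge D-O(1)$.

If $ti<D'$, then a form of degree $i$ vanishing on $Z$ vanishes on $T_{\mathrm{red}}$ by B\'ezout's theorem. Projecting $T_{\mathrm{red}}$ to a plane curve of degree $t$, we obtain
\[
\HF_Z(i)\ge\HF_{T_{\mathrm{red}}}(i)\ge ti-t^2\qquad\text{for }ti<D'.
\]
As $\HF_Z$ is nondecreasing, $\HF_Z(i)\ge\min(ti,D)-O(1)$ for all $i$. Also $\HF_Z(i)=D$ for $i\ge D$. Therefore
\[
\Delta(Z)\le\frac{D^2}{2t}+O(D)=\gamma\,\frac{d^2}{2s}+O(d).
\]
Now (\ref{key}) with $n=\gamma$ gives $N+\pi\le d^2/(2s)+O(d)$. Since $N\ge\reg X-O(d)$, the theorem follows.
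\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
The lower bounds are Theorem \ref{thmA}. For the first upper bound, apply Theorem \ref{thmB} with $\varepsilon=1/(4e)$. For the second, apply it with $\varepsilon=1/8$. The constant $c$ does not depend on $e$, and $R(d,1)=d$.
\end{proof}

\section{Questions}\label{questions}

For a fixed codimension, Corollary \ref{corC} leaves a gap between the leading coefficients. The gap is largest in $\PP^4$.

\begin{question}
Is the maximal regularity of a surface of degree $d$ equal to $\frac{d^2}{12}+o(d^2)$? More generally, does $R(d,e)/d^2$ converge as $d\to\infty$, and to what limit?
\end{question}

Theorem \ref{thmB} reduces the first question to a special situation. Fix $\eta>0$. A surface of large degree with $\reg X\ge(\frac1{12}+\eta)d^2$ lies on a threefold of degree $s$ with $2e\le s\le5$. So it lies on a quartic or quintic hypersurface in $\PP^4$.

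Our estimates require $d$ to be large compared with $e$. It would be interesting to know whether the same order of magnitude persists in the whole range.

\begin{question}
Is there an absolute constant $c$ such that $R(d,e)\le c\,d^2/e$ for all $d>e\ge1$?
\end{question}

\end{document}
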